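\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newtheorem{define}{Definition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[Hall-magnetohydrodynamics system]{Finite-time blow-up for the $2\frac12$-dimensional Hall-magnetohydrodynamics system with magnetic diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B44; 35B65; 76W05}
\keywords{Blow-up; Hall-magnetohydrodynamics; magnetic diffusion; smooth force.}

\begin{abstract}
We construct finite-time singularities for the $2\frac12$-dimensional Hall-magnetohydrodynamics system with the full magnetic diffusion $-\Delta b$ and zero viscous diffusion, on $\mathbb R^2$ and on $\mathbb T^2$. The initial data are smooth and the equation of the magnetic field is unforced. The equation of the velocity carries a force that is smooth in space and time up to and including the blow-up time. On $\mathbb T^2$ the force can be arbitrarily small and the initial data a steady state. The horizontal velocity and the current density stay bounded, but their $H^s$-norms become unbounded for every $s>0$. This is an effect of the Hall term, without which the horizontal velocity remains bounded in $H^1$. The case of full viscous diffusion remains open.
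\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation from physics and real-world applications}
The magnetohydrodynamics (MHD) system treats a conducting fluid as a single fluid. At short length scales the electrons drift relative to the ions, and accounting for this drift leads to the Hall-MHD system of Lighthill \cite{L60}. It is a standard model for magnetic reconnection and for weakly ionized astrophysical disks. In the latter setting magnetic diffusion is far stronger than viscous diffusion, and the Hall term is known to destabilize shear flows \cite{K08}.

A flow with three components that depends on two spatial variables is called $2\frac12$-dimensional ($2\frac12$-D). For the Euler, Navier-Stokes and MHD systems, the vertical components of such a flow are passive. The Hall term couples them back to the horizontal components, and a basic question of the subject is whether this coupling can produce a singularity. We show that it can, even in the presence of the physical magnetic diffusion, when viscous diffusion is absent and a smooth mechanical force acts. In summary:
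\begin{enumerate}
\item On $\mathbb R^2$, a smooth solution loses all of its Sobolev regularity in finite time (Theorem \ref{Theorem 2.1}).
\item On $\mathbb T^2$, an arbitrarily small force drives a steady shear flow in a uniform magnetic field to the same kind of singularity (Theorem \ref{Theorem 2.2}).
\end{enumerate}

\subsection{Previous works}
Let $\mathbb D$ be $\mathbb R^2$ or $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$. The velocity $u$ and the magnetic field $b$ map $[0,T)\times\mathbb D$ to $\mathbb R^3$, and $j\triangleq\nabla\times b$ is the current density, computed with $\partial_3=0$. We write $F_h\triangleq(F_1,F_2)$ for the horizontal part of a vector $F$. We also set $k^\perp\triangleq(-k_2,k_1)$ and $\hat k\triangleq k/|k|$ for $k\in\mathbb R^2$. With pressure $\pi$, force $f$, viscosity $\nu\geq0$, magnetic diffusivity $\eta\geq0$ and Hall parameter $\epsilon\geq0$, the $2\frac12$-D Hall-MHD system is
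\begin{subequations}\label{hall}
\begin{align}
&\partial_tu+(u\cdot\nabla)u+\nabla\pi=\nu\Delta u+(b\cdot\nabla)b+f,\\
&\partial_tb+(u\cdot\nabla)b+\epsilon\nabla\times(j\times b)=\eta\Delta b+(b\cdot\nabla)u,\\
&\nabla\cdot u=\nabla\cdot b=0.
\end{align}
\end{subequations}

Global weak solutions of the viscous and resistive system were constructed in \cite{ADFL11}. Chae, Degond and Liu \cite{CDL14} proved local well-posedness for $\eta>0$ and $\nu\geq0$, and fractional magnetic diffusion was treated in \cite{CWW15}. For $\nu,\eta>0$, Chae and Lee \cite{CL14} showed that a $2\frac12$-D solution stays smooth as long as
\begin{equation}\label{CL}
\int_0^T\|j\|_{BMO}^2\,dt<\infty,
\end{equation}
and they pointed out that global regularity is open. We refer to \cite{BKS24,JS26} for further criteria, small data, and eventual regularity.

For large data, global regularity has been obtained by strengthening the magnetic diffusion. Rahman and Yamazaki \cite{RY22,RY23} found cancellations in the Hall term which show that the strong diffusion $(-\Delta)^{\frac32}$ is needed only on $b_h$. In \cite[Theorem 2.3]{RY23} the components $u_h$ and $b_3$ carry only $(-\Delta)^\alpha$ with $\alpha>\frac12$, and $u_3$ carries $-\Delta$. In \cite[Remark 2.3 (2)]{RY23} they ask how much further the diffusion can be reduced, and they compare with the 2-D MHD system with zero viscous diffusion. For that system the $H^1$-norm is bounded \cite{LZ09,CW11}, and any magnetic diffusion $(-\Delta)^\alpha$ with $\alpha>1$ gives global regularity \cite{CWY14}.

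In the opposite direction, singularity formation \cite{CW16} and ill-posedness \cite{JO22} are known when $\eta=0$, and norm inflation is known for the electron MHD system with weak fractional diffusion \cite{YZ26}. Forced electron MHD is considered in \cite{D25}. In three dimensions one may take $b\equiv0$ and use the recent blow-up theorems for the Euler equations and the forced Navier-Stokes equations \cite{O26a,O26b}. This says nothing about the $2\frac12$-D case, where solutions with $b\equiv0$ are globally smooth. We are not aware of an earlier finite-energy singularity for \eqref{hall} with $\eta>0$, smooth data and a smooth force.

\subsection{Motivation from previous works}\label{Subsection 1.3}
The works \cite{RY22,RY23} control the Hall term by estimating the magnetic field. We look instead at what it does to the velocity. This subsection is heuristic.

Take $\nu=0$ and $\eta=\epsilon=1$. Add to a smooth solution $(\bar u,\bar b)$ a short wave with wave vector $\lambda k$ and velocity $(v\hat k^\perp,w)\sin(\lambda k\cdot x)$. For large $\lambda$ the magnetic perturbation adjusts instantly to the velocity. The resulting Lorentz force is an operator of order zero, and one finds
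\begin{equation}\label{ode}
\dot k=-M^Tk,\qquad \frac{d}{dt}(|k|v)=|k|(mw-av),\qquad \dot w=-(m+\hat k^\perp\cdot\nabla\bar u_3)v-aw,
\end{equation}
where $M\triangleq(\partial_l\bar u_i)_{i,l=1}^2$ and
\begin{equation}\label{symbols}
c\triangleq\bar b_h\cdot\hat k,\qquad a\triangleq\frac{c^2}{1+c^2},\qquad m\triangleq\frac{c^3}{1+c^2}.
\end{equation}
Without the Hall term $m$ is replaced by zero, and the system is triangular. With it, $u_3$ generates horizontal vorticity, as the temperature does in the Boussinesq system. A vertical shear of size $G$ then amplifies arbitrarily short waves at a rate comparable to $\sqrt G$. This is a short-wave form of the Hall-shear instability \cite{K08}; equations of the type \eqref{ode} go back to \cite{FV91,LH91}. Magnetic diffusion contributes only the bounded damping rate $a$.

We let each amplified wave create a steeper shear, which amplifies the next wave. This strategy is due to C\'ordoba and Mart\'inez-Zoroa \cite{CM23,CM24}. It was carried out for the Boussinesq system by C\'ordoba, La\'in-Sanclemente and Mart\'inez-Zoroa \cite{CLM25}, and with smooth forces by Alp\"oge and Buckmaster \cite{AB26}; see also \cite{ABC26}. The paper \cite{AB26} is the closest to ours in method. From this line of work we take three ideas: a wave is seeded at a negligible amplitude, its vorticity is returned to zero before the next wave grows, and its oscillatory errors are corrected to high order while the slowly varying ones are left in the force.

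Our proof uses no result from these papers. Its additional ingredients are the reduction to \eqref{ode}, the exact solution of the quasilinear equation for $b$ at every stage, and a way of removing the vorticity by two auxiliary unstable waves, which never modifies an earlier stage.

\section{Statement of main results}
From now on $\nu=0$ and $\eta=\epsilon=1$. On $\mathbb R^2$, all positive values of $\eta$ and $\epsilon$ reduce to this case by rescaling $t$, $x$, $u$ and $b$. We write $H^\infty\triangleq\bigcap_lH^l(\mathbb D)$, and for a function on $[0,T]\times\mathbb D$,
\[
\|F\|_l\triangleq\sup_{t\in[0,T]}\ \max_{0\leq i\leq l}\|\partial_t^iF(t)\|_{H^l}.
\]

\begin{theorem}\label{Theorem 2.1}
Let $\mathbb D=\mathbb R^2$. There exist $T^*\in(0,1]$, divergence-free Schwartz vector fields $u^{\rm in},b^{\rm in}$, and a force $f\in C^\infty([0,T^*];H^\infty)$ with the following properties. The system \eqref{hall} with initial data $(u^{\rm in},b^{\rm in})$ has a solution $u,b\in C^\infty([0,T^*);H^\infty)$. The fields $u$, $b$ and $\nabla b$ extend to bounded continuous functions on $[0,T^*]\times\mathbb D$, and
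\begin{equation}\label{blowup}
\limsup_{t\nearrow T^*}\|u_h(t)\|_{H^s}=\limsup_{t\nearrow T^*}\|j_3(t)\|_{H^s}=\infty\qquad\text{for every }s>0.
\end{equation}
\end{theorem}

Smooth solutions are unique \cite{CDL14}, so there is no smooth solution with these data and this force on $[0,T^*]$.

\begin{theorem}\label{Theorem 2.2}
Let $\mathbb D=\mathbb T^2$, $K\in\mathbb N$ and $\varepsilon>0$. For every sufficiently large integer $G$, the conclusions of Theorem \ref{Theorem 2.1} hold with the initial data
\begin{equation}\label{steady}
u^{\rm in}=(0,0,-\sin(Gx_2)),\qquad b^{\rm in}=(1,0,0),
\end{equation}
which form a steady solution of the unforced system, and with $T^*\leq\varepsilon$ and $\|f\|_K\leq\varepsilon$.
\end{theorem}

\begin{remark}\label{Remark 2.1}
\indent
\begin{enumerate}
\item The Hall term causes the singularity. If it is removed, then $\|u_h\|_{H^1}$ is bounded on $[0,T^*)$ for all smooth data and forces; we recall the proof in Subsection \ref{Subsection 6.2}.
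\item Estimates such as those of \cite{RY22,RY23} are insensitive to a smooth force. Theorem \ref{Theorem 2.1} therefore places a limit on the question in \cite[Remark 2.3 (2)]{RY23}: no such estimate can yield global regularity with $-\Delta b$ as the only diffusion.
\item Since $j$ is bounded, the criterion \eqref{CL} does not extend to the forced system with $\nu=0$.
\end{enumerate}
\end{remark}

\begin{remark}
Three questions are not settled here.
\begin{enumerate}
\item Global regularity for $\nu>0$ remains open. The diffusion $-\Delta u$ would damp the waves that we use.
\item For the same reason that the velocity is essential to \eqref{ode}, we obtain nothing for the electron MHD system.
\item Our construction needs the force. We do not know whether $f=0$ is possible.
\end{enumerate}
\end{remark}

Section \ref{Section 3} justifies \eqref{ode} for the nonlinear system. Theorems \ref{Theorem 2.1} and \ref{Theorem 2.2} are proved in Sections \ref{Section 4} and \ref{Section 5}. Standard energy estimates are collected in the Appendix.

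\section{The instability within the Hall term}\label{Section 3}
Let $\mathbb P$ be the Leray projection, and define
\[
\mathcal F(u,b)\triangleq\mathbb P[\partial_tu+(u\cdot\nabla)u-(b\cdot\nabla)b],\qquad
\mathcal I(u,b)\triangleq\partial_tb-\Delta b+\nabla\times((j-u)\times b).
\]
A divergence-free pair with $\mathcal I(u,b)=0$ solves \eqref{hall} with $f=\mathcal F(u,b)$.

\begin{define}\label{admissible}
Let $R\geq4$ and $T\leq1$. A divergence-free pair $u,b\in C^\infty([0,T];H^\infty)$ is \emph{$R$-admissible} if $u$ is odd in $x$, $b$ is even in $x$, $\mathcal I(u,b)=0$, and
\begin{equation}\label{adm}
\|u\|_{L^\infty_{t,x}}+\|b\|_{L_t^\infty W_x^{1,\infty}}\leq A-R^{-\frac12},\qquad
\|u\|_l+\|b(0)\|_{H^l}\leq R^{\kappa_l}\quad\forall\,l\geq0.
\end{equation}
\end{define}

Here $A$ and $\kappa_l\geq1$ are absolute constants. They are fixed large enough for Step 4 below and for the starting pairs \eqref{start} and \eqref{steady}. The origin is a stagnation point of an admissible pair, and the coefficients of \eqref{ode}-\eqref{symbols} are always evaluated there. The next proposition attaches a wave to a given solution of \eqref{ode}.

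\begin{proposition}\label{Proposition 3.1}
For each integer $K\geq4$ there exist $N\geq2$ and $Q_0\geq2K$ such that the following holds for all $Q\geq Q_0$. Let $(\bar u,\bar b)$ be $R$-admissible on $[0,T]$, and set
\[
\lambda\triangleq R^Q,\qquad\delta\triangleq\lambda^{-\frac1K}.
\]
Let $t_0\in[0,T)$ satisfy $\int_{t_0}^T|M|\,dt\leq1$. Let $k$ and $Y=(v,w)\neq0$ solve \eqref{ode} on $[t_0,T]$, with $|k(t_0)|=1$ and
\begin{equation}\label{hyp}
|Y|\leq\delta,\qquad|Y(t')|\leq R|Y(t)|\ \text{ for }t'\leq t,\qquad|Y(t)|\leq\lambda^{-3K}\ \text{ for }t\leq t_0+R^{-1}.
\end{equation}
Then there is a $\lambda^N$-admissible pair $(u,b)$ on $[0,T]$, equal to $(\bar u,\bar b)$ on $[0,t_0]$, with the following properties.
\begin{enumerate}
\item $\|\mathcal F(u,b)-\mathcal F(\bar u,\bar b)\|_K+\|u-\bar u\|_{L^\infty_{t,x}}+\|b-\bar b\|_{L_t^\infty W_x^{1,\infty}}\leq\delta^{\frac12}\leq R^{-1}$.
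\item There is a function $\Omega(t)$, which also depends continuously on $k(t_0)$ and $Y(t_0)$, such that for $t\in[t_0,T]$ and at $x=0$,
\begin{gather*}
|\Omega-\lambda|k|v|+\Big|\frac{d}{dt}(\Omega-\lambda|k|v)\Big|\leq\lambda\delta^{\frac12}|Y|,\\
|\nabla(u_h-\bar u_h)-\Omega\,\hat k^\perp\otimes\hat k|\leq1,\qquad
|\nabla(u_3-\bar u_3)-\lambda wk|\leq1+\lambda\delta^{\frac12}|Y|.
\end{gather*}
\item If $|v|\geq\delta/R$ and $|c^2w-cv|\geq\delta/R$ at a time $t\geq t_0+R^{-1}$, then both $\|u_h(t)\|_{H^s}$ and $\|j_3(t)\|_{H^s}$ are at least $\lambda^s\delta^3$, for all $s\in(0,1)$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Proposition 3.1}]
We write $R^C$ for a power whose exponent may depend on $K$, on $N$, and on the number of derivatives taken, but not on $Q$. Such powers absorb constants because $R\geq4$. Only finitely many of them are needed, and $Q_0$ is chosen last, so that all of them are at most $\delta^{-\frac14}$. By \eqref{adm} and Proposition \ref{Proposition 6.1} (1), every derivative of $\bar u$ and $\bar b$ is bounded by $R^C$.

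\medskip\noindent\emph{Step 1: The phase and the propagator.}
Let $\Xi(t,y)$ be the flow of $\bar u_h$ with $\Xi(t_0,y)=y$, so that $\Xi(t,0)=0$. Let $\ell\triangleq R^{-C_0}$ for a large absolute constant $C_0$. A continuity argument based on $\int|M|\,dt\leq1$ gives
\[
|\Xi(t,y)|\leq e^2|y|,\qquad\int_{t_0}^T|\nabla\bar u_h(t,\Xi(t,y))|\,dt\leq2\qquad\text{for }|y|\leq\ell.
\]
Hence every derivative of $\Xi$ and of its inverse is bounded by $R^C$, with $C$ independent of $C_0$. On the tube $\mathcal T\triangleq\{(t,\Xi(t,y)):|y|\leq\ell\}$ define
\[
S(t,\Xi(t,y))\triangleq k(t_0)\cdot y,\qquad\xi\triangleq\nabla S,\qquad D_t\triangleq\partial_t+\bar u_h\cdot\nabla.
\]
Then $S$ is odd, $D_tS=0$, $\xi(t,0)=k(t)$, and $e^{-2}\leq|\xi|\leq e^2$.

In the last two equations of \eqref{ode}, replace $k$ by $\xi$ and evaluate all coefficients along $\Xi(\cdot,y)$. Write the resulting system as $\dot X=\mathcal A(t,y)X$, and let $U_y(t,t')$ be its propagator. We claim that
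\begin{equation}\label{prop}
|U_y(t,t')|\leq R^C\frac{|Y(t)|}{|Y(t')|}\qquad\text{for }t_0\leq t'\leq t\leq T,\ |y|\leq\ell.
\end{equation}
First let $y=0$, and write a solution as $X=p_1Y+p_2Y^\perp$. The Wronskian of $Y$ and $X$ is $p_2|Y|^2$, and the trace of $\mathcal A$ is $-2a-\frac{d}{dt}\log|k|$. With \eqref{hyp}, this gives
\[
|p_2(t)|\leq e\,\frac{|Y(t')||X(t')|}{|Y(t)|^2}\leq eR^2\frac{|X(t')|}{|Y(t')|}.
\]
The equation for $X$ gives $|\dot p_1|\leq2|\mathcal A||p_2|$, and \eqref{prop} follows for $y=0$. For general $y$ we have $|\mathcal A(t,y)-\mathcal A(t,0)|\leq R^C\ell$. Duhamel's formula and Gronwall's inequality multiply the bound by at most $\exp(R^C\ell)$, which is at most $e$ if $C_0$ is large.

\medskip\noindent\emph{Step 2: The errors of a wave.}
Near the origin write $u_h=\nabla^\perp\phi$ and $b_h=\nabla^\perp\psi$, and let $\{F,F'\}\triangleq\nabla^\perp F\cdot\nabla F'$. Then $j=(-\nabla^\perp b_3,\Delta\psi)$, and
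\begin{align*}
\nabla^\perp\cdot\mathcal F_h&=\mathcal E_1\triangleq\partial_t\Delta\phi+\{\phi,\Delta\phi\}-\{\psi,\Delta\psi\},\\
\mathcal F_3&=\mathcal E_2\triangleq\partial_tu_3+\{\phi,u_3\}-\{\psi,b_3\},\\
\mathcal I_h=\nabla^\perp\mathcal E_3,\quad&\phantom{{}={}}\mathcal E_3\triangleq\partial_t\psi+\{\phi+b_3,\psi\}-\Delta\psi,\\
\mathcal I_3&=\mathcal E_4\triangleq\partial_tb_3+\{\phi,b_3\}+\{\psi,\Delta\psi-u_3\}-\Delta b_3.
\end{align*}

A \emph{profile} is a smooth function of $(t,x,\theta)$ that is supported in $\mathcal T$ and $2\pi$-periodic in $\theta$, and whose $\theta$-mean $\langle\cdot\rangle$ vanishes. Four profiles $Z=(\Phi,W,\Psi,\Theta)$ define the divergence-free wave
\begin{equation}\label{wave}
u'\triangleq(\lambda^{-1}\nabla^\perp\Phi,\ W),\qquad b'\triangleq(\lambda^{-2}\nabla^\perp\Psi,\ \lambda^{-1}\Theta),
\end{equation}
where $\theta=\lambda S(t,x)$ is substituted before differentiating. Thus $\nabla$ acts on a profile as $\nabla+\lambda\xi\partial_\theta$, whereas $D_t$ produces no factor $\lambda$. The bracket of two profiles acts as
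\begin{equation}\label{bracket}
\{F,F'\}+\lambda\big(\partial_\theta F\,\xi^\perp\cdot\nabla F'-\partial_\theta F'\,\xi^\perp\cdot\nabla F\big),
\end{equation}
which contains no $\lambda^2$.

We also need a divergence-free correction $\tilde b(t,x)$ that does not depend on $\theta$, and we write $\mathbf Z\triangleq(Z,\tilde b)$. Let $E_i(t,x,\theta)$ be the change of $\mathcal E_i$ when \eqref{wave} is added to $(\bar u,\bar b+\tilde b)$. Set
\[
V\triangleq|\xi|\partial_\theta\Phi,\qquad P_1\triangleq|\xi|^2\partial_\theta^2\Psi,\qquad P_2\triangleq|\xi|\partial_\theta\Theta,
\]
and within this step and the next let $c=\bar b_h\cdot\hat\xi$. Collecting powers of $\lambda$ with the help of \eqref{bracket}, we obtain
\begin{equation}\label{expansion}
(\lambda^{-1}E_1,E_2,E_3,\lambda^{-1}E_4)=\mathcal LZ+\lambda^{-1}\mathcal L'Z+\mathcal Q(\mathbf Z,\mathbf Z),
\end{equation}
where
\begin{equation}\label{L}
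\mathcal LZ\triangleq\begin{pmatrix}
\partial_\theta\big[D_t(|\xi|V)-|\xi|cP_1\big]\\
D_tW+(\hat\xi^\perp\cdot\nabla\bar u_3)V-cP_2\\
-c(V+P_2)-P_1\\
|\xi|\partial_\theta\big[c(P_1-W)-P_2\big]
\end{pmatrix}.
\end{equation}
Here $\mathcal L'$ is a linear and $\mathcal Q$ a bilinear differential operator. Their coefficients are polynomials in $\lambda^{-1}$ whose derivatives are bounded by $R^C$, and every term of $\mathcal Q$ contains a profile.

Terms that are linear in $Z$ have zero mean, and the terms of $E_3$ and $E_4$ that are quadratic in $Z$ carry no positive power of $\lambda$. Hence the non-oscillating part of $\mathcal I(\bar u+u',\bar b+\tilde b+b')$ is
\begin{equation}\label{mean}
\mathcal I(\bar u,\bar b+\tilde b)+(\nabla^\perp\langle E_3\rangle,\langle E_4\rangle)=\mathcal M\tilde b+\mathcal Q'(\mathbf Z,\mathbf Z).
\end{equation}
The operator $\mathcal Q'$ is bilinear and divergence-free, with coefficients of the same kind, and $\mathcal M$ is the linearization \eqref{M} of $\mathcal I(\bar u,\cdot)$ at $\bar b$.

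The last two rows of \eqref{L} vanish exactly when
\begin{equation}\label{slave}
P_1=\frac{c^2W-cV}{1+c^2},\qquad P_2=-\frac{c^2V+cW}{1+c^2}.
\end{equation}
When they do, the first two rows vanish exactly when $D_t(V,W)=\mathcal A(V,W)$. This is the derivation of \eqref{ode}.

\medskip\noindent\emph{Step 3: Correction of the errors.}
We write $\mathbf Z=\mathcal O(\mu)$ if each derivative of $Z$ is bounded pointwise, and each derivative of $\tilde b$ is bounded in $L^2_x$, by $R^C\mu|Y(t)|$. Let $\mathbf L\triangleq(\mathcal L,\mathcal M)$. We claim that the equation $\mathbf L\mathbf Z=\mathbf F$, with $\mathbf F=\mathcal O(\mu)$ vanishing near $t_0$, has a solution $\mathbf L^{-1}\mathbf F=\mathcal O(\mu)$ vanishing near $t_0$.

For $\mathcal L$, we invert $\partial_\theta$ on functions of zero mean and eliminate $P_1,P_2$ by the last two rows. This leaves the system $\dot X=\mathcal AX+\mathcal O(\mu)$ along each trajectory, with $\theta$ as a parameter. Duhamel's formula and \eqref{prop} bound $X$ and, inductively, its derivatives in $(y,\theta)$. Time derivatives are read off from the equation. For $\mathcal M$, the claim follows from Proposition \ref{Proposition 6.1} (2) and the second inequality in \eqref{hyp}.

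Fix an even cutoff $\chi$ that is supported in the unit ball and equals one for $|y|\leq\frac12$. Let $\zeta(t)$ be a rescaling of a fixed cutoff, vanishing near $t_0$ and equal to one for $t\geq t_0+R^{-1}$. Define $\mathbf Z_0\triangleq(Z_0,0)$ by \eqref{slave} and
\[
(V_0,W_0)(t,\Xi(t,y),\theta)\triangleq\zeta(t)\chi(y/\ell)\,U_y(t,t_0)Y(t_0)\sin\theta.
\]
Then $\mathbf Z_0=\mathcal O(1)$. The last two rows of $\mathcal LZ_0$ vanish, and the first two are $\mathcal O(1)$ and supported in $t\leq t_0+R^{-1}$. Set
\[
\mathbf N(\mathbf Z)\triangleq\big(\lambda^{-1}\mathcal L'Z+\mathcal Q-\langle\mathcal Q\rangle,\ \mathcal Q'\big),\qquad
\mathbf Z_{n+1}\triangleq\mathbf Z_0-\mathbf L^{-1}\mathbf N(\mathbf Z_n).
\]
Since $\lambda^{-1}\leq\delta$ and $|Y|\leq\delta$, induction gives $\mathbf Z_{n+1}-\mathbf Z_n=\mathcal O(\delta^{n+1})$. We stop at $\mathbf Z\triangleq\mathbf Z_J$ with $J\triangleq KN$, and obtain
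\begin{equation}\label{residual}
\mathbf Z-\mathbf Z_0=\mathcal O(\delta),\qquad
\mathbf L(\mathbf Z-\mathbf Z_0)+\mathbf N(\mathbf Z)=\mathbf N(\mathbf Z_J)-\mathbf N(\mathbf Z_{J-1})=\mathcal O(\lambda^{-N}).
\end{equation}
At every step $\Phi,\Theta,\tilde b$ are even and $W,\Psi$ are odd under $(x,\theta)\mapsto(-x,-\theta)$.

Extend $\mathbf Z$ by zero to $t<t_0$, and set $u^a\triangleq\bar u+u'$ and $b^a\triangleq\bar b+\tilde b+b'$. After the substitution $\theta=\lambda S$, each derivative costs at most $R^C\lambda$. Therefore
\begin{equation}\label{size}
\|u'\|_{L^\infty_{t,x}}+\|b^a-\bar b\|_{L_t^\infty W_x^{1,\infty}}\leq R^C\delta,\qquad
\|u'\|_l+\|u^a\|_l+\|b^a\|_l\leq\lambda^{2l+1},
\end{equation}
the latter for all $l$ up to any bound fixed in terms of $K$. Moreover, \eqref{expansion}, \eqref{mean} and \eqref{residual} give $\|\mathcal I(u^a,b^a)\|_0\leq\lambda^{2-N}$.

\medskip\noindent\emph{Step 4: The exact magnetic field.}
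We mollify the wave, so that \eqref{adm} will hold for all $l$ simultaneously. Fix a smooth probability density on $\mathbb R\times\mathbb R^2$ that is even in $x$ and supported in $\{0\leq t\leq1,\ |x|\leq1\}$. Let $\varrho$ be its rescaling to the length $\lambda^{-N}$, and define
\[
u\triangleq\bar u+\varrho*u'.
\]
This is odd and divergence-free, and it equals $\bar u$ on $[0,t_0]$. By \eqref{size} we have $\|u-u^a\|_l\leq\lambda^{2l+4-N}$, and hence $\|\mathcal I(u,b^a)\|_0\leq\lambda^{-N/2}$ for large $N$.

Let $b$ solve $\mathcal I(u,b)=0$ with $b(0)=\bar b(0)$. By uniqueness, $b$ is even and equals $\bar b$ on $[0,t_0]$. Consider a time interval starting at $0$ on which $\|u\|_{L^\infty}+\|b\|_{W^{1,\infty}}\leq A+1$. On this interval, parts (3) and (1) of Proposition \ref{Proposition 6.1} give
\[
\|b-b^a\|_0\leq C\lambda^{-N/2},\qquad\|b-b^a\|_{2K+6}\leq\lambda^{C_K},
\]
with $C_K$ independent of $N$. We extend $b-b^a$ by zero to negative times and use the interpolation inequality $\|F\|_l\leq C_l\|F\|_0^{1/4}\|F\|_{2l}^{3/4}$. We can then fix $N\geq2K+2$, depending only on $K$, so that
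\begin{equation}\label{close}
\|u-u^a\|_{K+3}+\|b-b^a\|_{K+3}\leq\lambda^{-2K-10}.
\end{equation}
Together with \eqref{size}, this yields
\[
\|u\|_{L^\infty_{t,x}}+\|b\|_{L_t^\infty W_x^{1,\infty}}\leq A-R^{-\frac12}+R^{-1}\leq A-\lambda^{-N/2}.
\]
By continuity, $b$ exists and satisfies these bounds on all of $[0,T]$.

Finally, $\|\varrho*u'\|_l\leq C_l\lambda^{2lN}$ for every $l$, where $C_l$ depends only on the fixed density. If $\kappa_l\geq2l+\log_2(2C_l)$, then
\[
\|u\|_l+\|b(0)\|_{H^l}\leq R^{\kappa_l}+C_l\lambda^{2lN}\leq\lambda^{N\kappa_l}.
\]
Thus $(u,b)$ is $\lambda^N$-admissible.

\medskip\noindent\emph{Step 5: The force.}
By \eqref{size} and \eqref{close}, $\|\mathcal F(u,b)-\mathcal F(u^a,b^a)\|_K\leq\lambda^{-1}$. Since $\tilde b=\mathcal O(\delta)$, we also have $\|\mathcal F(\bar u,\bar b+\tilde b)-\mathcal F(\bar u,\bar b)\|_K\leq R^C\delta^2$.

It remains to estimate $\mathcal F(u^a,b^a)-\mathcal F(\bar u,\bar b+\tilde b)$. Its third component is $E_2$. Its horizontal part is divergence-free, has zero mean if $\mathbb D=\mathbb T^2$, and has curl $E_1$. The function $E_1$ is supported in the unit ball and has zero integral. It therefore suffices to bound $\|E_1\|_K+\|E_2\|_K$ after the substitution $\theta=\lambda S$.

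By \eqref{expansion}, \eqref{residual} and the last inequality in \eqref{hyp}, the oscillating parts contribute at most
\[
R^C\lambda^{2K+1}(\lambda^{-3K}+\lambda^{-N})\leq R^C\lambda^{-1}.
\]
The means do not depend on $\theta$, so differentiating them costs no power of $\lambda$. The mean $\langle E_2\rangle$ is a component of $\langle\mathcal Q\rangle$, and contributes at most $R^C\delta^2$. For $E_1$ we use the identity $\{\phi,\Delta\phi\}=\nabla^\perp\cdot\nabla\cdot(\nabla^\perp\phi\otimes\nabla^\perp\phi)$, together with $\langle(\nabla+\lambda\xi\partial_\theta)F\rangle=\nabla\langle F\rangle$. They give
\[
\langle E_1\rangle=\nabla^\perp\cdot\nabla\cdot\langle u_h'\otimes u_h'-b_h'\otimes b_h'\rangle,
\]
which also contributes at most $R^C\delta^2$. With \eqref{size} and \eqref{close}, this proves (1).

\medskip\noindent\emph{Step 6: The wave near the origin.}
At $x=0$ we have $S=0$, and \eqref{wave} gives
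\[
\nabla u_h'=\lambda|k|\,\partial_\theta V\ \hat k^\perp\otimes\hat k+O(R^C|Y|),\qquad
\nabla u_3'=\lambda\,\partial_\theta W\,k+O(R^C|Y|).
\]
Also $\partial_\theta(V_0,W_0)(t,0,0)=\zeta Y$, and $|(1-\zeta)Y|\leq\lambda^{-3K}$. By \eqref{residual} and \eqref{close}, (2) holds with
\[
\Omega\triangleq\lambda|k|\big(v+\partial_\theta(V-V_0)(t,0,0)\big).
\]
The profile $V$ is obtained from $k(t_0)$ and $Y(t_0)$ by finitely many operations, each continuous in the $C^\infty$ topology. Hence $\Omega$ depends continuously on these data.

To prove (3), let $|x|\leq2\delta$ and $t\geq t_0+R^{-1}$. Then $\nabla S=k+O(R^C\delta)$, and by \eqref{slave}, \eqref{residual} and \eqref{close},
\begin{align*}
u_h-\bar u_h&=v\hat k^\perp\sin(\lambda S)+O(R^C\delta^2),\\
j_3-\bar j_3&=\frac{c^2w-cv}{1+c^2}\sin(\lambda S)+O(R^C\delta^2),
\end{align*}
where $c$ is again evaluated at the origin. Translation by $x_0\triangleq\pi k/(\lambda|k|^2)$ changes $\lambda S$ by $\pi+O(R^C\delta)$. It changes $\bar u_h$ and $\bar j_3$ by $O(R^C\lambda^{-1})$. An integration by parts shows that $\int_{|x|\leq\delta}\sin^2(\lambda S)\,dx\geq\delta^2$. Consequently, for $F=u_h$ and $F=j_3$,
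\[
\frac{\delta^2}{CR}\leq\|F(\cdot+x_0)-F\|_{L^2}\leq2|x_0|^s\|F\|_{H^s}.
\]
Since $|x_0|\leq e\pi/\lambda$, this implies (3).
\end{proof}

\section{Proof of Theorem \ref{Theorem 2.1}}\label{Section 4}
We iterate the following configuration: near the origin there is a steep vertical shear across the magnetic field, and almost no horizontal flow.

\begin{define}\label{balanced}
Let $G$ be large, $\sigma\triangleq1/\log G$ and $B>0$. A pair $(u,b)$ is \emph{$(G,B)$-balanced on $[t_0,T]$} if the following conditions hold.
\begin{enumerate}
\item $T=t_0+2\sigma^{-4}G^{-\frac12}$, and the pair is $R$-admissible on $[0,T]$ for some $R$ with $G\leq R\leq\exp(\sigma^{-\frac32})$.
\item There is a positively oriented orthonormal basis $(e_1,e_2)$ of $\mathbb R^2$ such that, for $t\in[t_0,T]$ and at $x=0$,
\begin{equation}\label{bal}
|\nabla u_3+Ge_2|\leq\sigma^{20}G,\qquad|\nabla u_h|\leq\sigma^{20}G^{\frac12},\qquad|b_h-Be_1|\leq\sigma^{20}.
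\end{equation}
\end{enumerate}
\end{define}

\begin{proposition}\label{Proposition 4.1}
For each integer $K\geq4$ there exists $G_*(K)$ with the following property. Let $(u,b)$ be $(G,B)$-balanced on $[t_0,T]$, with $G\geq G_*(K)$ and $B\in[\frac12,2]$. Then there is a pair $(u^+,b^+)$ that equals $(u,b)$ on $[0,t_0]$ and is $(G^+,B^+)$-balanced on an interval $[t_0^+,T^+]\subset(t_0,T]$. It satisfies $G^+\geq G^2$, $|B^+-B|\leq\sigma$, and, on $[0,T^+]$,
\begin{equation}\label{increment}
\|\mathcal F(u^+,b^+)-\mathcal F(u,b)\|_K+\|u^+-u\|_{L^\infty_{t,x}}+\|b^+-b\|_{L_t^\infty W_x^{1,\infty}}\leq\frac3G.
\end{equation}
Moreover, at some time $\tilde t\in(t_0,t_0^+)$,
\begin{equation}\label{lower}
\min\big\{\|u_h^+(\tilde t)\|_{H^s},\|j_3^+(\tilde t)\|_{H^s}\big\}\geq(G^+)^{s-\frac3K}\qquad\forall\,s\in(\tfrac3K,1).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Proposition 4.1}]
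We apply Proposition \ref{Proposition 3.1} three times. The third wave becomes the new shear. The first two tilt its wave vector in such a way that, at one instant, it is perpendicular to the magnetic field and carries no vorticity.

We fix $Q\geq Q_0$, depending only on $K$ and large enough for Step 4 below. The $i$-th application has the parameters
\[
R_1\triangleq R,\qquad\lambda_i\triangleq R_i^Q,\qquad\delta_i\triangleq\lambda_i^{-\frac1K},\qquad R_{i+1}\triangleq\lambda_i^N.
\]
Thus
\begin{equation}\label{loglambda}
\log\lambda_i\leq C_K\sigma^{-\frac32}\qquad\text{for }i=1,2,3.
\end{equation}
In this proof, implicit constants are absolute and in particular uniform in $B\in[\frac12,2]$. The number $G$ is large in terms of $K$. Vectors are written in the basis $(e_1,e_2)$.

\medskip\noindent\emph{Step 1: Rescaling.}
Set $\tau\triangleq\sqrt G(t-t_0)-\sigma^{-4}$, and restrict all pairs to $\tau\leq2$. In terms of $z\triangleq\sqrt G|k|v$, the system \eqref{ode} becomes
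\begin{equation}\label{scaled}
\frac{dk}{d\tau}=-\frac{M^Tk}{\sqrt G},\qquad
\frac{dz}{d\tau}=|k|mw-\frac{az}{\sqrt G},\qquad
\frac{dw}{d\tau}=pz-\frac{aw}{\sqrt G},
\end{equation}
where $p\triangleq-(m+\hat k^\perp\cdot\nabla\bar u_3)/(G|k|)$.

Let $k_\beta\triangleq(\sin\beta,\cos\beta)$ for $\beta\in(0,\frac\pi2]$. If we neglect the errors in \eqref{bal} and the negative powers of $G$, then $k=k_\beta$ is constant, $c=B\sin\beta$ and $p=\sin\beta$. The growth rate and the ratio $z/w$ of the growing mode are then
\[
\gamma(\beta)\triangleq\frac{B^{\frac32}\sin^2\beta}{(1+B^2\sin^2\beta)^{\frac12}},\qquad r(\beta)\triangleq\frac{\gamma(\beta)}{\sin\beta}.
\]
Accordingly, we write the exact equations for $X\triangleq(z/r(\beta),w)$ as
\[
\frac{dX}{d\tau}=\gamma(\beta)\begin{pmatrix}0&1\\1&0\end{pmatrix}X+E(\tau)X.
\]
Suppose that $X$ starts at a multiple of $(1,1)$, and that $\int|E|\,d\tau\leq\varkappa\leq1$ on an interval beginning at $\tau=-\sigma^{-4}$. Then Gronwall's inequality gives, on that interval,
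\begin{equation}\label{gronwall}
X(\tau)=w^*e^{\gamma(\beta)\tau}\big((1,1)+O(\varkappa)\big),
\end{equation}
where the constant $w^*$ is at our disposal.

\medskip\noindent\emph{Step 2: Two auxiliary waves.}
Let $\beta_1\triangleq\frac\pi2$, $\beta_2\triangleq\frac\pi4$ and $\gamma_i\triangleq\gamma(\beta_i)$. Then $\gamma_1>\gamma_2>0$, uniformly in $B$. Set
\[
\rho\triangleq\sigma^{\frac13},\qquad q(\tau)\triangleq\rho e^{\gamma_2\tau}.
\]
We will check that each of the three backgrounds $(\bar u,\bar b)$ satisfies, for $-\sigma^{-4}\leq\tau\leq2$ and at $x=0$,
\begin{equation}\label{background}
\frac{|M|}{\sqrt G}+\Big|\frac{\nabla\bar u_3}{G}+e_2\Big|\lesssim q+\sigma^{20},\qquad|\bar b_h-Be_1|\lesssim\sigma^{20}.
\end{equation}
For the first background this is \eqref{bal}. It implies that $\int|M|\,dt\lesssim\rho$, and that every solution $k$ starting from a unit vector obeys
\begin{equation}\label{drift}
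|k(\tau)-k(-\sigma^{-4})|\lesssim q+\sigma^{16}.
\end{equation}

The wave $i\in\{1,2\}$ starts with the wave vector $k_{\beta_i}$. By \eqref{background} and \eqref{drift}, formula \eqref{gronwall} applies with $\varkappa\lesssim\rho$. We choose
\[
w^*\triangleq\frac{(-1)^i\rho G}{\lambda_i\sin\beta_i}.
\]
Then $|v|\leq|w|$ and $\lambda_i|Y|\leq G\leq\delta_i^{-1/2}$, so the first two conditions in \eqref{hyp} hold. The third holds by \eqref{loglambda}, because $t\leq t_0+R_i^{-1}$ implies $\tau\leq1-\sigma^{-4}$.

All errors in Proposition \ref{Proposition 3.1} (2) are now $O(1)$. Hence the wave changes $\nabla\bar u_3/G$ by $O(q+G^{-1})$ and $\bar b_h$ by $O(G^{-1})$. Since $\lambda_i|k|v/\sqrt G=\lambda_iz/G$, it changes $M/\sqrt G$ by
\begin{equation}\label{shear}
(-1)^i\frac{\rho\gamma_ie^{\gamma_i\tau}}{\sin^2\beta_i}\,k_{\beta_i}^\perp\otimes k_{\beta_i}+O(\rho q+G^{-\frac12}).
\end{equation}
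Thus \eqref{background} holds for the next background. From now on $(\bar u,\bar b)$ includes both auxiliary waves, and $\lambda\triangleq\lambda_3$, $\delta\triangleq\delta_3$.

\medskip\noindent\emph{Step 3: The main wave.}
Define
\[
g(\tau)\triangleq e^{\gamma_1\tau}-e^{\gamma_2\tau},\qquad I(\tau)\triangleq-\int_{-\infty}^\tau g(\tau')^3\,d\tau',\qquad\mu_*\triangleq B^{\frac32}I(0).
\]
The function $g$ has the sign of $\tau$, so $I$ attains a positive maximum at $0$. Choose $\tau_0\in(0,1)$, independent of $B$, such that $I\geq\frac34I(0)$ on $[-\tau_0,\tau_0]$.

The main wave starts with the wave vector $k_\beta$, where $\beta=\mu\sigma$ and $\mu\in[\frac12\mu_*,2\mu_*]$ is to be chosen. By \eqref{drift}, $|k-e_2|\lesssim\sigma+q$. We insert \eqref{shear} into the first equation of \eqref{scaled}, and use $k_{\beta_i}^\perp\cdot e_2=k_{\beta_i}\cdot e_1=\sin\beta_i$. Integration gives
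\[
k\cdot e_1=\sin\beta+\rho g+O(\rho q+\sigma^{16}).
\]
Consequently
\begin{equation}\label{c}
c=B\rho\,g(\tau)+O(\sigma+\rho q),\qquad|c|+|p|\lesssim\sigma+q.
\end{equation}

First consider $\tau\leq\tau_1\triangleq-\sigma^{-\frac12}$. There $q\leq\sigma^{20}$, so $|k|m$ and $p$ differ from their model values by $O(\sigma^{16})$. Since $r(\beta)=B^{\frac32}\mu\sigma(1+O(\sigma))$, formula \eqref{gronwall} applies with $\varkappa\lesssim\sigma^{-1}\sigma^{16}\sigma^{-4}=\sigma^{11}$. We normalize the solution so that
\begin{equation}\label{tau1}
w(\tau_1)=-\frac\delta2,\qquad\text{and then}\qquad z(\tau_1)=-\frac{\delta\sigma}2\big(B^{\frac32}\mu+O(\sigma)\big).
\end{equation}
Because $\gamma(\beta)\gtrsim\sigma^2$, we have $|Y|\leq\exp(-\sigma^{-2}/C)$ for $\tau\leq1-\sigma^{-4}$. By \eqref{loglambda}, this is less than $\lambda^{-3K}$.

Next consider $\tau_1\leq\tau\leq2$. By \eqref{symbols} and \eqref{c}, and since $\rho^3=\sigma$,
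\[
\big||k|m-B^3\sigma g^3\big|\lesssim(\sigma+q)^2(\sigma+\rho q)+(\sigma+q)^4.
\]
The integral of the right side over $[\tau_1,2]$ is $O(\sigma\rho)$, and $\int_{\tau_1}^2|p|\,d\tau\lesssim\rho$. The coefficients of the system for $(z/\sigma,w)$ thus have bounded integrals, so $|z|/\sigma+|w|\lesssim\delta$. Integrating \eqref{scaled} from \eqref{tau1}, we conclude that
\begin{equation}\label{zw}
w=-\frac\delta2(1+O(\rho)),\qquad z=-\frac{\delta\sigma}2B^{\frac32}\big(\mu-B^{\frac32}I(\tau)+O(\rho)\big).
\end{equation}
In particular, all conditions in \eqref{hyp} hold for every $\mu$.

Let $\Omega$ be given by Proposition \ref{Proposition 3.1} (2). It differs from $\lambda z/\sqrt G$ by at most $\lambda\delta^{\frac32}$, and $\delta^{\frac12}\leq G^{-1}$. Hence
\[
\Omega=-\frac{\lambda\delta\sigma}{2\sqrt G}B^{\frac32}\big(\mu-B^{\frac32}I(\tau)+O(\rho)\big).
\]
Regard $c$ and $\Omega$ as continuous functions on the rectangle $(\tau,\mu)\in[-\tau_0,\tau_0]\times[\frac12\mu_*,2\mu_*]$. By \eqref{c}, $c$ is negative on the side $\tau=-\tau_0$ and positive on the side $\tau=\tau_0$. By the last display, $\Omega$ is positive on the side $\mu=\frac12\mu_*$ and negative on the side $\mu=2\mu_*$. The Poincar\'e-Miranda theorem states that two continuous functions with these sign conditions have a common zero. We fix the corresponding $\mu$, and denote the corresponding time by $t_0^+$:
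\begin{equation}\label{zero}
c(t_0^+)=0,\qquad\Omega(t_0^+)=0.
\end{equation}

Let $(u^+,b^+)$ be the pair produced by Proposition \ref{Proposition 3.1} for this $\mu$. Part (1) of that proposition, used three times, gives \eqref{increment}.

\medskip\noindent\emph{Step 4: The new pair is balanced.}
Define
\[
G^+\triangleq\lambda|w||k|\big|_{t=t_0^+}\in[\tfrac14\lambda\delta,\lambda\delta],\qquad e_2^+\triangleq\hat k(t_0^+),
\]
and complete $e_2^+$ to a positively oriented orthonormal basis $(e_1^+,e_2^+)$. By \eqref{zero} and \eqref{background}, $\bar b_h(t_0^+,0)=B^+e_1^+$ with $|B^+-B|\leq\sigma$. Since $K\geq4$, we have $\frac14\lambda^{\frac34}\leq G^+\leq\lambda$. It follows that $G^+\geq G^2$, and that $R^+\triangleq\lambda^N$ satisfies
\[
G^+\leq R^+\leq\exp\big((\log G^+)^{\frac32}\big).
\]
Let $\sigma^+\triangleq1/\log G^+$ and $T^+\triangleq t_0^++2(\sigma^+)^{-4}(G^+)^{-\frac12}$. Then
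\[
T^+-t_0^+\leq(G^+)^{-\frac13}\leq2\delta\leq G^{-\frac12},
\]
so $T^+$ lies in the range $\tau\leq2$.

The quantities $\nabla\bar u$, $\partial_t\bar b$, $\dot k$, $\dot c$ and $\dot w/\delta$ are bounded by $R_3^C$ for an absolute constant $C$. We take $Q$ so large that $R_3^C\leq\delta^{-\frac12}$. Then $\bar b_h(t,0)$, $k$, $c$ and $w/\delta$ vary by $O(\delta^{\frac12})$ on $[t_0^+,T^+]$. By Proposition \ref{Proposition 3.1} (1)-(2), on this interval and at $x=0$,
\[
\nabla u_3^+=-G^+e_2^++O(\delta^{\frac12}G^+),\qquad b_h^+=B^+e_1^++O(\delta^{\frac12}).
\]
By \eqref{zero} we also have $|c|\lesssim\delta^{\frac12}$ there, so \eqref{ode} gives $|\frac{d}{dt}(|k|v)|\lesssim c^2\delta\lesssim\delta^2$. Therefore $|\dot\Omega|\lesssim\lambda\delta^{\frac32}\lesssim\delta^{\frac12}G^+$. Using \eqref{zero} again, together with $\delta^{-1}\lesssim(G^+)^{\frac12}$, we find
\[
|\nabla u_h^+|\leq|\nabla\bar u_h|+|\Omega|+1\lesssim\delta^{\frac12}(\sigma^+)^{-4}(G^+)^{\frac12}.
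\]
Since $\delta\leq(G^+)^{-\frac1K}$ is smaller than any fixed power of $\sigma^+$, the inequalities \eqref{bal} hold for the new pair.

Finally, let $\tilde t$ correspond to $\tau=\tau_1$. At that time $c$ is comparable to $\sigma$, and by \eqref{tau1}, $|v|$ is comparable to $\sigma\delta/\sqrt G$. Hence $|c^2w-cv|$ is comparable to $\sigma^2\delta$. Since $R_3\geq G$, Proposition \ref{Proposition 3.1} (3) applies and gives \eqref{lower}.
\end{proof}

We can now prove Theorem \ref{Theorem 2.1}. With $\chi$ as in Section \ref{Section 3} and $G_0$ large, define
\begin{equation}\label{start}
\psi\triangleq e^{t\Delta}(-x_2\chi),\qquad u^0\triangleq(0,0,\Delta\psi+\sin(G_0\psi)),\qquad b^0\triangleq(\nabla^\perp\psi,0).
\end{equation}
Then $\mathcal E_3=\partial_t\psi-\Delta\psi=0$ and $\mathcal E_4=-\{\psi,\sin(G_0\psi)\}=0$, so $\mathcal I(u^0,b^0)=0$. Since $\psi$ is odd, $u^0$ is odd and $b^0$ is even. The norms $\|u^0\|_{L^\infty}$, $\|b^0\|_{W^{1,\infty}}$ and $\|b^0(0)\|_{H^l}$ are bounded independently of $G_0$, and $\|u^0\|_l\leq C_lG_0^{2l}$. Hence the pair is $G_0$-admissible. At the origin,
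\[
\nabla u_h^0=0,\qquad b_h^0=(1,0)+O(t),\qquad\nabla u_3^0=(0,-G_0)+O(1+G_0t).
\]
For large $G_0$ the pair is therefore $(G_0,1)$-balanced on $[t_0,T_0]$, where $t_0\triangleq0$ and $T_0\triangleq2(\log G_0)^4G_0^{-\frac12}$.

Fix $K_0\geq4$, and take $G_0\geq\max\{G_*(K_0),e^4\}$. Suppose that $(u^n,b^n)$ is $(G_n,B_n)$-balanced on $[t_n,T_n]$. Let $K_n$ be the largest integer in $[K_0,K_0+n]$ with $G_*(K_n)\leq G_n$. Proposition \ref{Proposition 4.1} with $K=K_n$ produces $(u^{n+1},b^{n+1})$. We have $G_{n+1}\geq G_n^2$, and so
\[
|B_n-1|\leq\sum_{i\geq0}\frac1{\log G_i}\leq\frac2{\log G_0}\leq\frac12.
\]
Thus the induction continues indefinitely, and $K_n\to\infty$.

The intervals $[t_n,T_n]$ are nested and their lengths tend to zero. Hence $t_n$ increases strictly to some $T^*\in(0,T_0]$, and every pair is defined on $[0,T^*]$. All pairs with index at least $n$ agree on $[0,t_n]$. They therefore define $u,b\in C^\infty([0,T^*);H^\infty)$ with $\mathcal I(u,b)=0$ and with the Schwartz initial data of \eqref{start}.

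By \eqref{increment}, the sequences $u^n$, $b^n$ and $\nabla b^n$ converge uniformly on $[0,T^*]\times\mathbb D$. Since $K_n\to\infty$, the forces $\mathcal F(u^n,b^n)$ converge on $[0,T^*]$ in every norm $\|\cdot\|_l$. Their limit $f$ belongs to $C^\infty([0,T^*];H^\infty)$ and equals $\mathcal F(u,b)$ for $t<T^*$. Thus $(u,b)$ solves \eqref{hall}.

Finally, let $s\in(0,1)$. The time $\tilde t_n$ from \eqref{lower} lies in $(t_n,t_{n+1})$, where $(u,b)=(u^{n+1},b^{n+1})$. For large $n$ we have $3/K_n\leq s/2$, and so
\[
\min\big\{\|u_h(\tilde t_n)\|_{H^s},\|j_3(\tilde t_n)\|_{H^s}\big\}\geq G_{n+1}^{s/2}\to\infty.
\]
This proves \eqref{blowup} for $s\in(0,1)$, and hence for all $s>0$. \qed

\section{Proof of Theorem \ref{Theorem 2.2}}\label{Section 5}
Let $(u^0,b^0)$ be the time-independent pair \eqref{steady}, and let $G_0\triangleq G$. It has the form \eqref{start} with $\psi=-x_2$, and it satisfies $\mathcal I(u^0,b^0)=\mathcal F(u^0,b^0)=0$. It is $G_0$-admissible, and the left sides of \eqref{bal} vanish with $B=1$.

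Propositions \ref{Proposition 3.1} and \ref{Proposition 4.1} were proved for both domains. We may therefore run the iteration of Section \ref{Section 4} with $K_0\triangleq\max\{K,4\}$. It yields a solution with the properties stated in Theorem \ref{Theorem 2.1}, and by \eqref{increment},
\[
\|f\|_K\leq\sum_{n\geq0}\frac3{G_n}\leq\frac6G,\qquad T^*\leq2(\log G)^4G^{-\frac12}.
\]
Both quantities are at most $\varepsilon$ for large $G$. \qed

\section{Appendix}
\subsection{Estimates for the magnetic field}
In this subsection the time interval has length at most one, and all vector fields are divergence-free and belong to $C^\infty_tH^\infty_x$. Constants may depend on $A$.

\begin{proposition}\label{Proposition 6.1}
\indent
\begin{enumerate}
\item Given $u$ and $b(0)$, the equation $\mathcal I(u,b)=0$ has a unique smooth solution, which continues as long as $\|b\|_{W^{1,\infty}}$ stays bounded. If $\|u\|_{L^\infty}+\|b\|_{W^{1,\infty}}\leq A+1$, then for all $l$,
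\[
\|b\|_l\leq C_l\big(1+\|u\|_{3l+2}+\|b(0)\|_{H^{3l+2}}\big)^{C_l}.
\]
\item Let $(\bar u,\bar b)$ be $R$-admissible, and let
\begin{equation}\label{M}
\mathcal M\tilde b\triangleq\partial_t\tilde b-\Delta\tilde b+\nabla\times\big((\nabla\times\tilde b)\times\bar b+(\bar j-\bar u)\times\tilde b\big).
\end{equation}
If $F$ vanishes near $t_0$, then the problem $\mathcal M\tilde b=F$, $\tilde b(t_0)=0$ has a unique smooth solution. For every $t$ and $l$, it satisfies $\|\tilde b\|_l\leq R^{C_l}\|F\|_{3l}$, with both norms taken over $[t_0,t]$.
\item If $\mathcal I(u,b)=0$, $b(0)=b^a(0)$ and $\|u\|_{L^\infty}+\|b^a\|_{W^{1,\infty}}\leq A+1$, then $\|b-b^a\|_0\leq C\|\mathcal I(u,b^a)\|_0$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Proposition 6.1}]
All three parts rest on the identity $(\xi\times b)\cdot\xi=0$ for $\xi\in\mathbb R^3$.

(1) Let $D$ be a spatial derivative of order at most $l$. Then
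\[
\frac12\frac{d}{dt}\|Db\|_{L^2}^2+\|\nabla Db\|_{L^2}^2=\int_{\mathbb D}\big[D(u\times b)-D(j\times b)+(Dj)\times b\big]\cdot Dj\,dx.
\]
The Moser product and commutator estimates, followed by Young's inequality, give
\[
\frac{d}{dt}\|b\|_{H^l}^2+\|\nabla b\|_{H^l}^2\leq C_l\big(\|u\|_{L^\infty}^2+\|b\|_{W^{1,\infty}}^2\big)\big(\|b\|_{H^l}^2+\|u\|_{H^l}^2\big).
\]
This estimate yields local existence by Friedrichs approximation, as in \cite{CDL14}, together with the continuation criterion and the bounds on spatial derivatives. Each time derivative is expressed by the equation in terms of two spatial derivatives. Uniqueness follows from the computation in (3).

(2) Since $\bar j-\bar u$ is bounded by an absolute constant,
\[
\frac{d}{dt}\|\tilde b\|_{L^2}^2+\|\nabla\tilde b\|_{L^2}^2\leq C\|\tilde b\|_{L^2}^2+\|F\|_{L^2}^2.
\]
For $l\geq1$, the same cancellation and Leibniz's rule give
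\[
\frac{d}{dt}\|\tilde b\|_{H^l}^2+\|\nabla\tilde b\|_{H^l}^2\leq R^{C_l}\|\tilde b\|_{H^l}^2+\|F\|_{H^l}^2.
\]
We apply Gronwall's inequality only to the first estimate. In the second, $\int\|\tilde b\|_{H^l}^2\,dt$ is controlled by the estimate of order $l-1$. Induction on $l$ gives
\[
\|\tilde b(t)\|_{H^l}\leq R^{C_l}\sup_{t'\leq t}\|F(t')\|_{H^l}.
\]
Time derivatives are again obtained from the equation, and existence follows by Friedrichs approximation.

(3) The difference $\hat b\triangleq b-b^a$ satisfies
\[
\partial_t\hat b-\Delta\hat b+\nabla\times\big((\nabla\times\hat b)\times b+(\nabla\times b^a-u)\times\hat b\big)=-\mathcal I(u,b^a).
\]
Taking the $L^2$-inner product with $\hat b$ gives $\frac{d}{dt}\|\hat b\|_{L^2}^2\leq C\|\hat b\|_{L^2}^2+\|\mathcal I(u,b^a)\|_{L^2}^2$, and the claim follows.
\end{proof}

\subsection{Proof of Remark \ref{Remark 2.1} (1)}\label{Subsection 6.2}
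This is the argument of \cite{LZ09,CW11}. If $\epsilon=0$, then $(u_h,b_h)$ solves the 2-D MHD system. Its energy identity bounds $\|u_h\|_{L^2}$ and $\int_0^{T^*}\|j_3\|_{L^2}^2\,dt$. With $\omega_3\triangleq\nabla^\perp\cdot u_h$, the equations for $\omega_3$ and $j_3$ give
\[
\frac12\frac{d}{dt}\big(\|\omega_3\|_{L^2}^2+\|j_3\|_{L^2}^2\big)+\|\nabla j_3\|_{L^2}^2\lesssim\|\omega_3\|_{L^2}\big(\|j_3\|_{L^2}\|\nabla j_3\|_{L^2}+\|\nabla f\|_{L^2}\big).
\]
Young's and Gronwall's inequalities then bound $\|\omega_3\|_{L^2}$ on $[0,T^*)$.

\end{document}
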